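\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CU}{\mathcal U}
\newcommand{\eps}{\epsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bt}{\mathbf t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\s}{\operatorname{c}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\tSp}{\widetilde{\operatorname{Sp}}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\CF}{\operatorname{CF}}
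\newcommand{\pair}[2]{\left<#1,#2\right>}

\begin{document}

\title[The Generic Conley Conjecture]{Hyperbolic Pseudo-Rotations and the Generic Conley Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the generic Conley conjecture: on every closed symplectic manifold, a $C^\infty$-generic Hamiltonian diffeomorphism has infinitely many periodic points. The conjecture hinges on hyperbolic pseudo-rotations, i.e., maps with finitely many periodic points all of which are hyperbolic. We show that such a map, if it exists, acquires a new periodic point or a homoclinic orbit under an arbitrarily small perturbation of an explicit type. For otherwise the intersection form on the quantum cohomology would be definite. The main new ingredient is a theorem locating the carrier of a spectral invariant for certain products of iterates about whose other fixed points almost nothing is known.
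\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
On many closed symplectic manifolds every Hamiltonian diffeomorphism has infinitely many periodic points. This is the Conley conjecture; see \cite{SZ,Hi,Gi,GG:rev} and the survey \cite{GG:survey}. It fails on ${\mathbb C}{\mathbb P}^n$ and on every manifold with a Hamiltonian circle action with isolated fixed points, because of irrational rotations and the pseudo-rotations built from them in the manner of \cite{AK}. The \emph{generic Conley conjecture}, going back to Ginzburg and G\"urel \cite{GG:generic}, asserts that on every closed symplectic manifold such maps are exceptional in the $C^\infty$-topology.

In the $C^1$-topology this follows from the closing lemma \cite{PR}. In the $C^\infty$-topology a closing lemma holds on surfaces \cite{AI}, but it fails for Hamiltonian flows in higher dimensions \cite{He}. The known cases of the conjecture rest on Floer theory. The first ones were obtained in \cite{GG:generic,GG:rev}. Sugimoto \cite{Su} proved it for $M^{2n}$ when $n$ is odd, or $M$ has non-zero odd homology, or the minimal Chern number exceeds one. Bai, Shelukhin, Wilkins and Xu \cite{BSWX} recently added manifolds on which a suitable quantum Steenrod power is undeformed.

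The difficulty is tied to the comparison of pseudo-rotations with rotations. Ginzburg and G\"urel \cite{GG:PRvsR} conjectured that a pseudo-rotation of ${\mathbb C}{\mathbb P}^n$ has the fixed-point data of a true rotation, and called certain hypothetical exceptions ghosts. A periodic point resembling a fixed point of a rotation, even in one direction, produces new periodic points under perturbation. What stands in the way of the generic Conley conjecture is therefore the most extreme kind of ghost.

\begin{Definition}
A \emph{hyperbolic pseudo-rotation} is a Hamiltonian diffeomorphism with finitely many periodic points, all of which are hyperbolic.
\end{Definition}

\subsection{Results}
Throughout the paper $(M^{2n},\omega)$, $n\geq 1$, is an arbitrary closed connected symplectic manifold.

\subsubsection{Generic existence of periodic points}

\begin{Theorem}[Generic Conley Conjecture]
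\label{thm:main}
For every $m$, the Hamiltonian diffeomorphisms of $M$ with at least $m$ periodic points contain a $C^\infty$-open and dense subset of $\Ham(M)$. Hence those with infinitely many periodic points form a residual set.
\end{Theorem}

The same proof gives the corresponding statement in the space of Hamiltonians $C^\infty(S^1\times M)$. We count all periodic points and make no claim about the homotopy classes of their orbits. The theorem is a consequence of the next result.

\begin{Theorem}[Instability]
\label{thm:unstable}
Let $\varphi$ be a hyperbolic pseudo-rotation with periodic points $x_1,\ldots,x_r$. For each $i$, let $g_i^s$ be the flow of a function $G_i$ whose maximum is attained only at $x_i$ and is non-degenerate. Then for some $i$ there are arbitrarily small $s\geq 0$ such that $\varphi g_i^s$ has more than $r$ periodic points or has an orbit homoclinic to $x_i$.
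\end{Theorem}

We do not prove that hyperbolic pseudo-rotations do not exist.

\subsubsection{Alternating words}
Suppose that Theorem \ref{thm:unstable} fails. Then each primitive idempotent $e$ of the quantum cohomology turns out to be carried, for all large iterates, by one fixed point $x$. The following picture, which is not used in the proof, suggests a contradiction. The unstable manifold of $x$ behaves as a Lagrangian of Euler characteristic one whose homology class is proportional to $e$. The sign of the self-intersection of such a Lagrangian depends only on $n$. Thus all numbers $\pair{e}{e}$ should have the same sign, although their sum is $\pair{1}{1}=0$.

To detect this sign by Hamiltonian Floer theory alone, we use two perturbations $\varphi_{\pm s}$ of $\varphi$ and the maps
\[
w_k=\varphi_{-s}^{-k}\varphi_s^k .
\]
The map $w_k^{-2}$ factors in two different ways into conjugates of powers of $\varphi_{\pm s}$, and comparing the two corresponding products in Floer homology gives the sign. For this we need to know that $x$ carries $e$ also for $w_k^2$, even though this map may have a multitude of other fixed points. This is Theorem \ref{thm:word}, the key result of the paper. Its proof, given in Section \ref{sec:proof}, exploits the fact that $w_k$ is \emph{monotone in $k$}: its spectral invariant is decreasing and bounded, while any carrier other than $x$ would make it decrease without bound.

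Two tools are adapted from earlier work. Following a Floer cycle through many small continuation steps goes back to Oh \cite{Oh}, and zero-energy pairs-of-pants have been used in \cite{Se,CGG}. The idea that a hyperbolic point is isolated in the Floer complex of high iterates is due to Ginzburg and G\"urel \cite{GG:hyp}, although we do not use their crossing energy theorem.

\section{Preliminaries}

\subsection{Conventions and notation}
Our sign conventions are those of \cite{GG:PRvsR}. Thus $i_{X_H}\omega=-dH$, the action of a loop with capping $D$ is $\CA_H=-\int_D\omega+\int H_t\,dt$, and the Conley--Zehnder index $\mu$ equals $n$ at a maximum of a small Morse function. The parity of $\mu$ is given by $(-1)^{\mu-n}=\operatorname{sign}\det(I-P)$, where $P$ is the linearized return map. For a hyperbolic orbit, $\mu$ equals the mean index and is homogeneous under iteration. Let $N\geq 0$ be the generator of $c_1(\pi_2(M))$.

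Let $\Lambda$ be the field of series $\sum c_jT^{\lambda_j}$ with \emph{real} coefficients $c_j$ and real exponents $\lambda_j\to+\infty$. The least exponent of $\lambda\in\Lambda$ is denoted by $\nu(\lambda)$. We write $\lambda\approx\lambda'$ if the leading terms agree. The sign of the leading coefficient makes $\Lambda$ an ordered field.

The quantum cohomology $\QH=H^*(M;\Lambda)$ carries the quantum product $*$, the extension of $\nu$, and the non-degenerate intersection form. We have
\[
\pair{a*b}{c}=\pair{a}{b*c},\qquad \nu(a*b)\geq\nu(a)+\nu(b),\qquad \pair{1}{1}=0 .
\]

\subsection{Floer homology and spectral invariants}
We use ordinary, non-equivariant Floer theory in characteristic zero. For general $M$ it is constructed by virtual techniques; see \cite{FOOO} and also \cite{FO,Pa}. For weakly monotone $M$, see \cite{MS}. We list the properties we need.

Let $H$ be non-degenerate. Each capped one-periodic orbit has an orientation line, defined by the determinant line of a capping operator. Its generators $\pm\bx$ span the complex $\CF(H)$ over $\Lambda$, recapping by $A$ being multiplication by $T^{\omega(A)}$. The action of $\lambda\bx$ is the action of the capped orbit minus $\nu(\lambda)$, and the action $\CA$ of a chain is the maximum over its terms. The homology is identified with $\QH$, with $H^j(M)$ in degree $n-j$ modulo $2N$.

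The spectral invariant $\s(a,H)$ is the infimum of the actions of cycles representing $a\neq 0$. It extends continuously to all $H$, is increasing in $H$, and depends only on the homotopy class $\psi$ of the flow and on the mean value of $H$. It is invariant under conjugation of $\psi$, and
\begin{gather}
\s(a*b,\psi_1\psi_2)\leq \s(a,\psi_1)+\s(b,\psi_2),\qquad \s(a,\mathit{id})=-\nu(a),\label{eq:triangle}\\
\s(z,\psi^{-1})=-\inf\{\s(a,\psi)\mid \nu(\pair{a}{z})\leq 0\};\label{eq:dual}
\end{gather}
see \cite{FOOO} and, for \eqref{eq:dual}, also \cite{EP,Us}.

A Hamiltonian connection on a sphere with two or three cylindrical ends defines a chain-level continuation map, pairing or product. On $\QH$ these induce the identity, $\pair{\cdot}{\cdot}$ and $*$, respectively. Their coefficients are virtual counts of solutions of the Floer equation, about which we use only two facts.
\begin{itemize}
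\item[(V1)] A coefficient vanishes if the compactified moduli space is empty. The energy of any element of this space is non-negative, and equals the total input action minus the output action plus the integral of the curvature.
\item[(V2)] Suppose that the compactified moduli space is a single smooth solution with invertible linearized operator. Then the coefficient is the sign given by linear gluing of orientation lines. It depends only on this operator and is constant under deformations through invertible operators with non-degenerate ends.
\end{itemize}

\section{Background results on hyperbolic pseudo-rotations}

The content of this section is essentially known; cf.\ \cite{GG:generic,Su}.

\begin{Lemma}
\label{lemma:basic}
Let $\varphi$ be a hyperbolic pseudo-rotation. Then $n$ is even and $H^{odd}(M;\R)=0$. All periodic points are fixed, and the Floer differential of $\varphi^k$ vanishes for all $k\neq 0$. Moreover, $\varphi$ is generated by a Hamiltonian for which every fixed point is a constant orbit whose constant capping has index zero.
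\end{Lemma}

\begin{proof}
Let $d$ be a common period. Every linearized return map $P$ of $\varphi^{2d}$ is the square of a hyperbolic matrix, so $\det(I-P)$ has sign $(-1)^n$. Hence all indices of $\varphi^{2d}$ are even. It follows that $n$ is even and the odd cohomology vanishes. By the Lefschetz formula, $\varphi^{2d}$ has exactly $r=\dim H^*(M;\R)$ fixed points. Since $\dim \CF(\varphi)\geq r$, all of them are fixed points of $\varphi$ with contractible orbits and even indices. Thus all differentials vanish.

The indices of $\varphi^k$ lie in $k\Z+2N\Z$ and include $n$ and $n-2$. As $k$ is arbitrary, $N=1$, and so each $x_i$ has a capping $D_i$ of index zero. Since $\dim M\geq 4$, we may assume that $D_i(\zeta)\neq D_j(\zeta)$ for $i\neq j$ and all $\zeta$ in the disk. Evaluation at $(x_1,\ldots,x_r)$ is a fibration of $\Ham(M)$ over the configuration space. Lifting the disk $(D_1,\ldots,D_r)$, we deform the isotopy to the required one.
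\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:unstable}]
Let $\CU_m$ be the open set of maps with at least $m$ periodic points, each non-degenerate for its minimal period. Composing with a small flow supported near one point of an orbit and fixing that point, we can keep the orbit and vary the derivative there freely. Thus every map with at least $m$ periodic points lies in the closure of $\CU_m$.

Suppose that $\CU_m$ is not dense. Then there is a non-empty open set $\CO$ of maps with fewer than $m$ periodic points. No map in $\CO$ has an orbit homoclinic to a hyperbolic periodic point. Indeed, a perturbation as above would make the orbit transverse and create infinitely many periodic points \cite{Sm}.

Choose $\varphi\in\CO$ with the largest possible number $r$ of periodic points. We may assume that all linearized return maps have simple eigenvalues which are not roots of unity. Suppose that one of these eigenvalues, at a point $x$, lies on the unit circle. A perturbation $\varphi_s\in\CO$, $s\in[0,1]$, which slightly rotates its eigenplane changes the mean index of $x$. It keeps all periodic points of $\varphi$, so by maximality it creates no others. Hence $x$ is a uniformly isolated fixed point of the family $\varphi_s^k$ for every multiple $k$ of its period, and its local Floer homology is independent of $s$. This homology is non-zero and supported within distance $n$ of the mean index \cite{GG:gap}. For large $k$ this is a contradiction.

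Thus $\varphi$ is a hyperbolic pseudo-rotation. For small $s$, the maps $\varphi g_i^s$ lie in $\CO$, so they have at most $r$ periodic points and no homoclinic orbits. This contradicts Theorem \ref{thm:unstable}.
\end{proof}

\section{Leading terms}

Fix a point $x\in M$. Let $\CH_x$ be the space of Hamiltonians with $H_t(x)=0$ and $dH_t(x)=0$. Let $\CG_x$ be the group of their flows, taken up to homotopy with fixed endpoints through such flows. For $\psi\in\CG_x$, the constant orbit $x$ with constant capping has zero action, and $D\psi\in\tSp(T_xM)$.

We call $\psi$ \emph{admissible} if $x$ is non-degenerate. Nothing is required of the other fixed points. The index and the orientation line of $x$ are then denoted by $\mu(\psi)$ and $o(\psi)$. They depend only on $D\psi$. An \emph{approximation} of $\psi$ is a non-degenerate Hamiltonian which is $C^\infty$-close to a chosen Hamiltonian $H\in\CH_x$ generating $\psi$ and equals $H$ near $x$.

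\begin{Definition}
Let $\psi$ be admissible and let $\bx$ be a generator of $o(\psi)$. A class $a\in\QH$ is \emph{led by $\bx$ at $\psi$} if there is a \emph{gap} $\eps>0$ such that, for all sufficiently close approximations, $a$ is represented by a cycle $\bx+y$ with $\CA(y)\leq-\eps$. The class $a$ is \emph{carried by $x$ at $\psi$} if $\lambda a$ is led by a generator for some $\lambda\neq 0$.
\end{Definition}

The cycle is not required to minimize the action, and $a=0$ is allowed. If $\psi$ is non-degenerate with zero differential and $a$ is led by $\bx$, then $\s(a,\psi)=0$.

\begin{Lemma}
\label{lemma:flat}
Let $a$ and $a'$ be led by $\bx$ and $\bx'$ at $\psi$ and $\psi'$, respectively.
\begin{itemize}
\item[(i)] For $h\in\CG_x$, the class $a$ is led by a generator ${}^h\bx$ at $h\psi h^{-1}$.
\item[(ii)] If $\psi\psi'$ is admissible and $\mu(\psi\psi')=\mu(\psi)+\mu(\psi')-n$, then $a*a'$ is led by a generator $\bx\cdot\bx'$ at $\psi\psi'$.
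\item[(iii)] If $\psi'=\psi^{-1}$, then $\pair{a}{a'}\approx(\bx,\bx')$, where $(\bx,\bx')=\pm1$.
\end{itemize}
The operations ${}^h\bx$, $\bx\cdot\bx'$ and $(\bx,\bx')$ are isomorphisms of orientation lines. They are determined by the linearizations at $x$ and depend on them continuously.
\end{Lemma}

\begin{proof}
In each case the ends are joined by a flat Hamiltonian connection on a cylinder or a pair-of-pants $\Sigma$, with values in functions vanishing to second order at $x$. The constant map $x$ is a solution. Its linearized operator is $D\xi=(\nabla\xi)^{0,1}$, where $\nabla$ is a flat symplectic connection on $\Sigma\times T_xM$. A bounded solution of $D\xi=0$ decays exponentially. Its energy is a multiple of $\int\omega(\nabla\xi\wedge\nabla\xi)$, which vanishes by flatness and Stokes' formula. Thus $\xi$ is parallel, and hence zero. The index of $D$ is zero, by assumption in case (ii). Therefore $D$ is invertible, and (V2) defines the three operations.

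Now replace the ends by approximations and adjust the connection away from $x$. The curvature tends to zero as the approximations improve. We claim that there is $\hbar>0$ such that, for close approximations, the constant map is the only element of the compactified moduli space with all inputs at $x$ and energy below $\hbar$.

Otherwise there is a sequence of other such elements with energy tending to zero. They have no bubbles and converge on compact sets to a horizontal section. A cylinder of small energy cannot leave a fixed neighborhood of the isolated orbit $x$. Hence this section is $x$, the convergence is uniform, and there is no breaking. Rescale by the maximal distance to $x$. In the limit we get a non-zero bounded solution of $D\xi=0$, or of the translation-invariant linear equation at one of the ends. Neither exists.

By (V1), the operation applied to the input generators gives the output generator, or the number $(\bx,\bx')$, plus terms of action at most $-\hbar+o(1)$. All terms involving the remainders $y$ have action at most $-\eps+o(1)$. This proves the lemma.
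\end{proof}

The proof of (i) with $h=\mathit{id}$ shows that the definition does not depend on $H$. It also shows that it is enough to find the cycle for one approximation, provided that this approximation is sufficiently close in terms of the gap.

Next, let $H^\sigma\in\CH_x$, $\sigma\in[0,1]$, be a smooth family generating $\psi_\sigma$. The \emph{rate} of a one-periodic orbit $\gamma$ of $H^\sigma$ is
\[
R(\gamma)=\int_0^1\partial_\sigma H_t^\sigma(\gamma(t))\,dt .
\]

\begin{Lemma}
\label{lemma:drift}
Assume that all $\psi_\sigma$ are admissible, and identify the lines $o(\psi_\sigma)$ by continuity. Assume that, for some $\kappa\geq0$, every orbit other than $x$ has rate $R<-\kappa$.
\begin{itemize}
\item[(i)] If $a$ is led by $\bx$ at $\psi_0$, then it is led by $\bx$ at $\psi_1$. The same conclusion holds if $\psi_0$ is non-degenerate and $a$ is represented by a cycle $\bx+y$, where $y$ involves only other orbits and $\CA(y)\leq 0$.
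\item[(ii)] Every $a\neq0$ is carried by $x$ at $\psi_1$ or satisfies $\s(a,\psi_1)\leq\s(a,\psi_0)-\kappa$.
\end{itemize}
\end{Lemma}

\begin{proof}
The orbits other than $x$ form a compact family, so $R\leq-\kappa-2\eps$ on them for some $\eps>0$. Divide $[0,1]$ into steps of length $\delta$, and choose approximations of size at most $\delta^2$ at the division points. Let $\Phi$ be the continuation map for one step, defined by $H^{\sigma+\delta\beta(\tau)}$ and an interpolation of the perturbations. Here $\beta$ increases from $0$ to $1$ on $[0,1]$.

We claim that for small $\delta$
\begin{equation}
\label{eq:step}
\Phi=\Pi+\Phi',
\end{equation}
where $\Pi$ sends $\bx$ to $\bx$ and kills all other orbits, and $\Phi'$ lowers the action by at least $(\kappa+\eps)\delta$. Indeed, consider a sequence of solutions $u$, with $\delta\to0$, which lower the action by less than this amount. By (V1), their energy is $O(\delta)$. Hence on $[0,1]\times S^1$ they subconverge to a one-periodic orbit $\gamma$ of some $H^\sigma$, and the curvature term equals
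\[
\delta\iint\beta'(\tau)\,\partial_\sigma H(u)\,d\tau\,dt+O(\delta^2)=\delta R(\gamma)+o(\delta).
\]
If $\gamma\neq x$, the action drops by at least $(\kappa+2\eps)\delta-o(\delta)$, a contradiction. If $\gamma=x$, then $u$ is eventually constant, as in the proof of Lemma \ref{lemma:flat}. The linearized operator of the constant solution is close to the invertible translation-invariant one, so this solution contributes $\Pi$. This proves \eqref{eq:step}.

Fix such a $\delta$. Consider a cycle of action at most $\ell$ with $x$-component $\lambda\bx$. If $\CA(\lambda\bx)\leq\ell-\kappa\delta$, then by \eqref{eq:step} its image has action at most $\ell-\kappa\delta$. Otherwise the image is $\lambda\bx+y$ with $\CA(y)\leq\CA(\lambda\bx)-\eps\delta$. By \eqref{eq:step} again, it keeps this form at all later steps. Since the gap $\eps\delta$ does not depend on the approximations, (i) and (ii) follow.
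\end{proof}

\section{Hyperbolic points vs.\ the intersection form}

From now on we assume that Theorem \ref{thm:unstable} fails for $\varphi$ and $G_1,\ldots,G_r$. The $r$ hyperbolic fixed points persist under small perturbations. Hence, for each $i$ and all small $s\geq0$, the map $\varphi g_i^s$ is a hyperbolic pseudo-rotation with no orbit homoclinic to $x_i$.

\subsection{Carriers of idempotents}
By Lemma \ref{lemma:basic}, $\QH$ is commutative. It is the orthogonal sum of the local algebras $e\QH$, where $e$ ranges over the primitive idempotents. Let $\fm_e$ be the maximal ideal of $e\QH$. We call $(e,z)$ a \emph{dual pair} if
\[
z\in e\QH,\qquad \fm_e*z=0,\qquad \pair{e}{z}\neq0 .
\]
The annihilator of $\fm_e$ in $e\QH$ is its orthogonal complement. Since $e\notin\fm_e$, every $e$ belongs to a dual pair.

\begin{Lemma}
\label{lemma:growth}
For a dual pair $(e,z)$ and any $\psi$,
\[
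\lim_{k\to\infty}\s(z,\psi^{-k})/k=-\lim_{k\to\infty}\s(e,\psi^k)/k .
\]
\end{Lemma}

\begin{proof}
The limit $f=\lim\s(e,\psi^k)/k$ exists by \eqref{eq:triangle}. By \eqref{eq:dual}, we have $\s(z,\psi^{-k})\geq-\s(e,\psi^k)-\nu(\pair ez)$.

For the opposite bound, use \eqref{eq:dual} to choose $a$ with $\nu(\pair az)\leq0$ and $\s(a,\psi^k)\leq1-\s(z,\psi^{-k})$. Write $e*a=a'+a''$, where $a''\in\fm_e$ and $a'$ lies in the field $L\subset e\QH$ of semisimple elements. Since $\pair{a'}{z}=\pair az$, we have $a'\neq 0$ and $\nu(a')\leq-\nu(z)$. On the finite extension $L$ of the complete field $\Lambda$, the function $\nu$ differs from a valuation by a bounded amount. Hence $\nu(a'^{-1})\geq-C$, with $C$ independent of $k$.

As $a''$ is nilpotent, the binomial formula gives $\nu((e*a)^{-m})\geq-mC-O(1)$ as $m\to\infty$, the inverse being taken in $e\QH$. Now $e=a^m*(e*a)^{-m}$, and \eqref{eq:triangle} yields $kf\leq\s(a,\psi^k)+C$. Thus $\s(z,\psi^{-k})\leq-kf+C+1$.
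\end{proof}

\begin{Proposition}
\label{prop:carrier}
Let $(e,z)$ be a dual pair. There exist a point $x$, a function $G\leq0$ vanishing only at $x$ and with non-degenerate Hessian there, and elements $\varphi_s=\varphi_0g^s\in\CG_x$, $|s|\leq s_0$, where $g^s$ is the flow of $G$ and $s_0>0$, with the following properties.
\begin{itemize}
\item[(a)] Each $\varphi_s$ is a hyperbolic pseudo-rotation with no orbit homoclinic to $x$, and $\mu(\varphi_s)=0$.
\item[(b)] For every large $k$ there are non-zero $\alpha_k,\beta_k\in\Lambda$ such that, for all $|s|\leq s_0$, the class $\alpha_ke$ is led by a generator at $\varphi_s^k$ and $\beta_kz$ is led by a generator at $\varphi_s^{-k}$. The generators depend continuously on $s$.
\end{itemize}
\end{Proposition}

\begin{proof}
Take a Hamiltonian $H$ as in Lemma \ref{lemma:basic}. For each $k$, the class $e$ is represented by a unique cycle in $\CF(\varphi^k)$. Choose $x=x_i$ which occurs in this cycle with maximal action for infinitely many $k$. Subtracting $H_t(x)$ from $H_t$, we may assume that $\varphi\in\CG_x$. Set $G=G_i-G_i(x)$ and $\psi_s=\varphi g^s$ for $0\leq s\leq4s_0$, with $s_0$ small.

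There is $c>0$ such that $G<-c$ at all other fixed points of $\psi_s$. Thus, with respect to $s$, the other orbits of $\psi_s^k$ have rates less than $-ck$. By Lemma \ref{lemma:drift}(i), $\s(e,\psi_s^k)$ is independent of $s$ for infinitely many $k$. Hence so is $\lim\s(e,\psi_s^k)/k$, and by Lemma \ref{lemma:growth} so is $\lim\s(z,\psi_s^{-k})/k$.

Apply Lemma \ref{lemma:drift}(ii) to $\psi_s^k$, $s\in[0,s_0]$, with $\kappa=cks_0$. For large $k$ the spectral invariant cannot drop by $\kappa$, so $e$ is carried by $x$ at $\psi_{s_0}^k$. By part (i), the same multiple of $e$ is led by a generator for all $s\geq s_0$. Now let $s$ decrease from $4s_0$ and consider $\psi_s^{-k}$. The rates are again less than $-ck$, and we obtain the same statement for $z$ and all $s\leq3s_0$. It remains to set $\varphi_s=\psi_{2s_0+s}$.
\end{proof}

We can now state the key result, which is proved in Section \ref{sec:proof}.

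\begin{Theorem}[Alternating Words]
\label{thm:word}
In the setting of Proposition \ref{prop:carrier}, let $s>0$ be sufficiently small. Then, for all sufficiently large even $k$, the class $e$ is carried by $x$ at $\big(\varphi_{-s}^{-k}\varphi_s^k\big)^2$.
\end{Theorem}

\subsection{Linear words}
Let $\CL$ be the space of pairs $(A,S)$, where $A\in\tSp(2n)$ is hyperbolic of index zero and $S$ is a negative definite quadratic form on $\R^{2n}$. The linearizations of $\varphi_0$ and $G$ at $x$ form such a pair.

The space $\CL$ is connected. Indeed, the endpoint of $A$ is conjugate to $\operatorname{diag}(C,(C^T)^{-1})$ with $C$ expanding, and $\det C>0$ since the index is even. Such a matrix $C$ can be joined to $2I$ through expanding matrices, and the lift of index zero is unique.

Denote by $B^s$ the flow of $S$. Set $A_s=AB^s$ and
\[
W=A_{-s}^{-k}\cdot B^{2t}\cdot A_s^l\cdot\big(AB^{2t}A^{-1}\big),\qquad 0\leq t\leq s .
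\]
We regard $W$ as a cyclic word in the \emph{letters} $A_s$, $A_{-s}^{-1}$, $B^{2t}$ and $AB^{2t}A^{-1}$. The last two are the \emph{joints}. Recentering and letting $k,l\to\infty$, we obtain bi-infinite \emph{limit words} of four types:
\[
\cdots A_sA_s\cdots,\qquad \cdots A_{-s}^{-1}A_{-s}^{-1}\cdots,
\]
\[
\cdots A_{-s}^{-1}B^{2t}A_s\cdots,\qquad \cdots A_s(AB^{2t}A^{-1})A_{-s}^{-1}\cdots .
\]
An \emph{itinerary} for a word is a sequence of points, each obtained from the previous one by applying the next letter, from right to left.

\begin{Lemma}
\label{lemma:linear}
Let $(A,S)$ range over a compact subset of $\CL$, and let $s>0$ be sufficiently small.
\begin{itemize}
\item[(i)] No limit word has a non-zero bounded itinerary.
\item[(ii)] For all large $k$ and $l$, locally uniformly in $s$, the element $W$ is hyperbolic and $\mu(W)=n$.
\end{itemize}
\end{Lemma}

\begin{proof}
(i) For the first two types this holds because $A_{\pm s}$ is hyperbolic. Let $E^+_s$ and $E^-_s$ be the unstable and stable subspaces of $A_s$. For the other two types we need to show that
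\begin{equation}
\label{eq:transverse}
B^{2t}E^+_s\cap E^+_{-s}=0\quad\text{and}\quad AB^{2t}A^{-1}E^-_{-s}\cap E^-_s=0 .
\end{equation}
Represent Lagrangian subspaces near $E_0^\pm$ by quadratic forms on $E_0^\pm$, so that the path $B^sE_0^\pm$ has velocity $S|_{E_0^\pm}$. Let $q^\pm$ be the velocity of $E_s^\pm$. Differentiating $E^\pm_s=AB^sE^\pm_s$ gives $q^\pm\circ A=q^\pm+S$. Therefore,
\[
q^+=\sum_{j\geq1}S\circ A^{-j}<0,\qquad q^-=-\sum_{j\geq0}S\circ A^j>0 .
\]
The two pairs of subspaces in \eqref{eq:transverse} differ by the forms
\[
2sq^++2tS+O(s^2)\quad\text{and}\quad -2sq^-+2tS\circ A^{-1}+O(s^2).
\]
Both are negative definite, and \eqref{eq:transverse} follows.

(ii) An eigenvector of $W$ with a unit eigenvalue gives a bounded complex itinerary. Normalize its maximal norm to one and recenter it at a maximum. If such eigenvectors existed for a sequence $k,l\to\infty$, the limit would contradict (i). Thus $W$ is hyperbolic.

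Its index is then constant under deformations. Enlarging the compact set by paths in $\CL$, we may assume that $t=0$ and that $(A,S)$ is a direct sum of planar pairs. It remains to treat the case $n=1$. There the real powers of $A_{\pm s}$ are defined. We have $A_s^l=e^{al}P+O(1)$ and $A_{-s}^{-k}=e^{a'k}P'+O(1)$, with $a,a'>0$ and projections $P,P'$ of rank one. By \eqref{eq:transverse}, $\operatorname{tr}P'P\neq0$. Hence $W$ is hyperbolic for all large real $k$ and $l$, and we may take $k=l$ to be an integer.

The path $\sigma\mapsto A_{-\sigma}^{-k}A_\sigma^k$, $\sigma\in[0,s]$, is generated by negative definite forms, so $\mu(W)\geq1$. A hyperbolic element of index zero turns every ray by less than $\pi$. Hence $W$ turns every ray by less than $2\pi$, and its mean index is less than $2$. Thus $\mu(W)=1$.
\end{proof}

We now attach a sign to $(A,S)$. Fix a small $s>0$ and a large $k$, and set
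\[
u=A_{-s}^k,\qquad v=A_s^{-k}.
\]
The powers of $u$ and $v$ have index zero. By Lemma \ref{lemma:linear}, applied to the inverses,
\[
\mu(v^2u)=\mu(uvu)=-n,\qquad \mu\big((vu)^2\big)=-2n .
\]
Hence each of the four multiplications in
\begin{equation}
\label{eq:two}
(vu)^2=(vuv^{-1})\cdot(v^2\cdot u)=v\cdot\big((uvu^{-1})\cdot u^2\big)
\end{equation}
satisfies the index condition of Lemma \ref{lemma:flat}(ii). Choose generators $\bu$, $\bv$, $\bu_2$, $\bv_2$, $\bt$ of the orientation lines of $u$, $v$, $u^2$, $v^2$, $(vu)^{-2}$, and put
\begin{equation}
\label{eq:signs}
\eps_1=\big(\bt,\ {}^v\bu\cdot(\bv_2\cdot\bu)\big),\qquad
\eps_2=\big(\bt,\ \bv\cdot({}^u\bv\cdot\bu_2)\big),\qquad
\eps_3=(\bu_2,\bv_2).
\end{equation}
In $\eps_3$ the generator $\bu_2$ is first transported along the path $A_\sigma^{2k}$, $\sigma\in[-s,s]$.

Each of the five generators occurs in \eqref{eq:signs} exactly twice. Therefore
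\[
\eps(A,S)=\eps_1\eps_2\eps_3=\pm1
\]
does not depend on their choice. It is continuous in $(A,S)$. Since $\CL$ is connected, \emph{any two points of $\CL$ have the same sign once $s$ is small and $k$ is large}. We do not need its value.

\subsection{Proof of Theorem \ref{thm:unstable}}

\begin{Proposition}
\label{prop:sign}
For every dual pair $(e,z)$ we have $\pair zz\neq0$. The sign of $\pair zz$ is the same for all dual pairs.
\end{Proposition}

\begin{proof}
Take the data from Proposition \ref{prop:carrier}, a small $s>0$ and a large even $k$. Let now $u=\varphi_{-s}^k$ and $v=\varphi_s^{-k}$. The classes
\[
\alpha_ke,\qquad\beta_kz,\qquad\alpha_{2k}e,\qquad\beta_{2k}z
\]
are led by generators $\bu,\bv,\bu_2,\bv_2$ at $u,v,u^2,v^2$. By Theorem \ref{thm:word}, a class $\gamma e$ is led by a generator $\bt$ at $(vu)^{-2}$.

Apply Lemma \ref{lemma:flat}(i) and (ii) to the two factorizations \eqref{eq:two}. We see that at $(vu)^2$ the class $\alpha_k^2\beta_{2k}\,z$ is led by ${}^v\bu\cdot(\bv_2\cdot\bu)$, and the class $\beta_k^2\alpha_{2k}\,z*z$ is led by $\bv\cdot({}^u\bv\cdot\bu_2)$. Pair both classes with $\gamma e$. Also pair $\alpha_{2k}e$ with $\beta_{2k}z$ at $\varphi_s^{\pm2k}$. By Lemma \ref{lemma:flat}(iii),
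\[
\gamma\alpha_k^2\beta_{2k}\pair ez\approx\eps_1,\qquad
\gamma\beta_k^2\alpha_{2k}\pair zz\approx\eps_2,\qquad
\alpha_{2k}\beta_{2k}\pair ez\approx\eps_3 .
\]
Multiplying these relations, we get
\[
\big(\gamma\alpha_k\beta_k\alpha_{2k}\beta_{2k}\pair ez\big)^2\pair zz\approx\eps(A,S),
\]
where $(A,S)$ is the linearization of $(\varphi_0,G)$ at $x$. Squares in $\Lambda$ are non-negative. Thus $\pair zz$ is non-zero and has sign $\eps(A,S)$. Given two dual pairs, we can use the same $s$ and $k$ for both, and so the two signs agree.
\end{proof}

To finish the proof, let $(e,z)$ be a dual pair. Since $\pair{1}{z*z}\neq0$ and $\fm_e*z=0$, we have $z\notin\fm_e$. Thus $z$ is invertible in $e\QH$, and $\fm_e=0$. Consequently, every $z'\in e\QH$ with $\pair{e}{z'}\neq0$ forms a dual pair with $e$.

If $\pair ee$ were zero, the element
\[
z'=z-\frac{\pair zz}{2\pair ez}\,e
\]
would give a dual pair with $\pair{z'}{z'}=0$, which is impossible. Hence $(e,e)$ is a dual pair for every $e$. By Proposition \ref{prop:sign}, the numbers $\pair ee$ are all positive or all negative. But their sum is $\pair11=0$. This contradiction proves Theorem \ref{thm:unstable}. \qed

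\section{Proof of the alternating words theorem}
\label{sec:proof}

We keep the notation of Proposition \ref{prop:carrier}. Fix $s\in(0,s_0]$ so small that Lemma \ref{lemma:linear} applies to all parameters in $(0,s]$. We treat two cases at once:
\[
(m,j)=(2,1)\quad\text{and}\quad(m,j)=(0,2).
\]
The second case is the assertion of the theorem. The first one supplies a lower bound needed for it. For $0\leq t\leq\sigma\leq s$, set
\[
w(k,\sigma,t)=\Big(\varphi_{-\sigma}^{-k}\cdot g^{2t}\cdot\varphi_\sigma^{k+m}\cdot\big(\varphi_0g^{2t}\varphi_0^{-1}\big)\Big)^j .
\]
By Lemma \ref{lemma:linear}, this element is admissible for $\sigma\in[s/2,s]$ and large $k$. We have $g^{2\sigma}=\varphi_{-\sigma}^{-1}\varphi_\sigma$ and $\varphi_0g^{2\sigma}\varphi_0^{-1}=\varphi_\sigma\varphi_{-\sigma}^{-1}$. It follows that
\begin{equation}
\label{eq:shift}
w(k,\sigma,\sigma)\ \text{ is conjugate to }\ w(k+2,\sigma,0).
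\end{equation}
Thus $k$ can be increased continuously, by a deformation which affects only the joints.

We generate $w$ by concatenating the Hamiltonians of its letters. Each of the letters $\varphi_\sigma=\varphi_0g^\sigma$, $\varphi_{-\sigma}^{-1}=g^\sigma\varphi_0^{-1}$, $g^{2t}$ and $\varphi_0g^{2t}\varphi_0^{-1}$ contains the flow of $G$ exactly once. Follow a fixed point $y$ of $w$ through the letters, and record the value of $|G|$ each time this flow is applied. Let $J(y)$ be the sum of these values over the joints, and $I(y)$ the sum over the other letters. Along a path $(\sigma,t)$ in the parameter space, the rate of $y$ is
\begin{equation}
\label{eq:rate}
R(y)=-\dot\sigma\,I(y)-2\dot t\,J(y).
\end{equation}

The proof rests on two lemmas. The first is the only place where the absence of homoclinic orbits is used.

\begin{Lemma}
\label{lemma:orbits}
For every $K>0$ there exist $\eta>0$ and $k_0$ with the following property. For $k\geq k_0$, $\sigma\in[s/2,s]$ and $t\in[0,\sigma]$, every fixed point $y\neq x$ of $w(k,\sigma,t)$ satisfies $I(y)>K$ or $J(y)>\eta$.
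\end{Lemma}

\begin{proof}
Assume the contrary. Then there is a sequence of fixed points $y\neq x$ with $k\to\infty$, $I\leq K$ and $J\to0$. We may assume that $\sigma$ and $t$ converge. Let $\rho>0$ be the maximal distance from $x$ to a point of the periodic itinerary of $y$, and recenter the itinerary at such a point. Passing to a subsequence, we have two cases.

Suppose first that $\rho$ is bounded away from zero. As $J\to0$, the points at the joints tend to $x$. All letters fix $x$, so the number of letters between the center and the nearest joint tends to infinity. In the limit we obtain a full orbit of $\varphi_\sigma$ or of $\varphi_{-\sigma}^{-1}$, different from $x$, along which $\sum|G|\leq K$. Since $G$ vanishes only at $x$, this orbit is homoclinic to $x$. This contradicts Proposition \ref{prop:carrier}(a).

Suppose now that $\rho\to0$. Rescale the itineraries by $1/\rho$ in a chart at $x$. The letters converge to their linearizations. In the limit we obtain a non-zero bounded itinerary of a limit word, which contradicts Lemma \ref{lemma:linear}(i).
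\end{proof}

\begin{Lemma}
\label{lemma:select}
Assume that $\s(e,w(k,s,0))$ is bounded from below as $k$ ranges over large even integers. Then there is $\gamma\neq0$ such that $\gamma e$ is led by a generator at $w(k,s,0)$ for all large even $k$.
\end{Lemma}

\begin{proof}
Let $C_-$ be the lower bound. Since $G\leq0$, monotonicity of spectral invariants gives
\[
\s(e,w(k,\sigma,0))\leq\s(e,w(k,0,0))=\s(e,\varphi_0^{mj})=:C_+
\]
for all $k$ and $\sigma$. We choose the constants in the following order. First take $K$ with $sK/2>C_+-C_-$. Then take $\eta$ and a large even $k_0$ as in Lemma \ref{lemma:orbits}. Finally take an integer $L$ so large that $\Delta=s/2L$ satisfies $\Delta K\leq s\eta$.

For $i=0,\ldots,L-1$, consider the path
\[
w(k_0+2i,\ \sigma,\ \theta\sigma),\qquad\sigma=s/2+(i+\theta)\Delta,\qquad\theta\in[0,1].
\]
By \eqref{eq:shift}, the end of each path is conjugate to the beginning of the next one. The first path starts at $w(k_0,s/2,0)$, and the last one ends at a conjugate of $w(k_0+2L,s,0)$. Along these paths $\dot\sigma=\Delta$ and $2\dot t\geq s$. By \eqref{eq:rate} and Lemma \ref{lemma:orbits}, every fixed point other than $x$ has rate
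\[
R<-\min\{\Delta K,\ s\eta\}=-\Delta K .
\]

Apply Lemma \ref{lemma:drift}(ii) to each path. If $e$ were not carried by $x$ at the end of any of them, the spectral invariant would drop in total by at least $L\Delta K=sK/2>C_+-C_-$. This is impossible. Hence some $\gamma e$ is led by a generator at the end of one of the paths. By Lemmas \ref{lemma:drift}(i) and \ref{lemma:flat}(i), the same is true at $w(k_0+2L,s,0)$.

From here on keep $\sigma=s$ and let $t$ run from $0$ to $s$. If $J(y)=0$, the itinerary of $y$ passes through $x$, and so $y=x$. Thus all other fixed points have negative rate. By the same two lemmas and \eqref{eq:shift}, the class $\gamma e$ remains led by a generator each time $k$ is increased by two.
\end{proof}

It remains to verify the assumption of Lemma \ref{lemma:select} in the two cases. By Proposition \ref{prop:carrier}(b), for large $k$ the number
\[
b_k=\s(e,\varphi_\sigma^k)=\nu(\alpha_k)
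\]
is independent of $\sigma\in[-s,s]$.

\emph{Step I: $(m,j)=(2,1)$.} Here $w=w(k,s,0)$ satisfies $\varphi_{-s}^k\,w=\varphi_s^{k+2}$. By \eqref{eq:triangle},
\[
\s(e,w)\geq b_{k+2}-b_k\geq-\s(e,\varphi_0^{-2}).
\]
Hence Lemma \ref{lemma:select} applies, and one class $\gamma e$ is led by a generator at $w$ for all large even $k$. By Lemma \ref{lemma:linear}, $\mu(w)=n$. Lemma \ref{lemma:flat}(ii) now shows that $\alpha_k\gamma e$ is led by a generator at $\varphi_s^{k+2}$. The differential of this map vanishes, and so
\[
b_{k+2}=b_k+\nu(\gamma)
\]
for all large even $k$. As a consequence, $b_{2k}-2b_k$ is constant for large even $k$.

\emph{Step II: $(m,j)=(0,2)$.} Now $w=w(k,s,0)=(\varphi_{-s}^{-k}\varphi_s^k)^2$, and
\[
\varphi_s^{2k}=\varphi_{-s}^k\cdot w\cdot\big(\varphi_s^{-k}\varphi_{-s}^k\varphi_s^k\big).
\]
By \eqref{eq:triangle} and conjugation invariance, $\s(e,w)\geq b_{2k}-2b_k$. This is bounded from below by Step I. Lemma \ref{lemma:select} shows that $e$ is carried by $x$ at $w$ for all large even $k$. This proves Theorem \ref{thm:word}, and with it Theorems \ref{thm:unstable} and \ref{thm:main}. \qed

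\end{document}
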